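\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{defin}[theor]{Definition}
\newtheorem{rem}[theor]{Remark}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\F{\mathbb F}\def\PP{\mathbb P}
\def\O{\mathcal O}\def\E{\mathcal E}\def\H{\mathcal H}\def\N{\mathcal N}
\def\Y{\mathcal Y}\def\cZ{\mathcal Z}\def\B{\mathcal B}\def\cQ{\mathcal Q}
\def\p{\mathfrak p}
\def\ch{{\rm ch}}\def\ach{\widehat{\rm ch}}\def\adeg{\widehat{\deg}}
\def\gr{{\rm gr}}\def\h{{\rm h}}
\title{Logarithmic derivatives of Artin $L$-functions and unitary Gauss--Manin bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Maillot and R\"ossler conjectured that the arithmetic Chern character of a relative motive with coefficients in a number field is governed by logarithmic derivatives of Artin $L$-functions. We prove the numerical form of their motivic conjecture, in every degree $l\geq 3$, for each eigenbundle with a single Hodge type. The Artin characters and the weight are arbitrary, the motive need not come from an abelian scheme, and the family may degenerate. The Euler product appears as the total effect of modifying the bundle by roots of Frobenius. What remains after these modifications is shown to vanish by a positivity argument.
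\end{abstract}

\section{Introduction}

In \cite[\S7]{MR}, Maillot and R\"ossler state a conjecture on the arithmetic Chern classes of log smooth relative motives with an action of a number field. They prove it for Dirichlet characters in two situations: for abelian schemes, and for the alternating sum of the Gauss--Manin bundles of a smooth family with an action of $\mu_n$. Their method cannot reach non-abelian characters, and they leave open the separation of the weights in the alternating sum. This text treats arbitrary characters, individual weights and degenerating families together, for eigenbundles with a single Hodge type.

Let $K$ be a finite Galois extension of $\Q$ with group $G$, and let $k\supseteq K$ be a number field. Let $f:X\to U$ be a smooth projective morphism of smooth $k$-varieties. Let $H$ be a direct summand of $R^wf_*\Omega^\bullet_{X/U}$, cut out by a relative algebraic correspondence, on which $K$ acts by relative algebraic correspondences. Then
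$$H=\bigoplus_{\tau\in G}H_\tau .$$
Call $\sigma\in G$ \emph{definite} if the Hodge filtration of $H_\sigma$ has a single jump. The Hodge metric of $H_\sigma$ is then flat. If some $\sigma$ is definite, then after a finite \'etale cover of $U$ the bundle $H$ extends without poles to a smooth compactification $Y$ (Proposition \ref{GM}). If $U$ is projective, we take $Y=U$.

Spread everything out over $\O_{k,S}$, for a large enough finite set $S$ of rational primes. Let $Z\subseteq Y$ be a subvariety of dimension $l-1$. Its normalised height $h_Z(\sigma)$ with respect to $\ach_l(\bar H_\sigma)$ is defined modulo
$$\Lambda_S:=\sum_{p\in S}\bar\Q\log p.$$
Put
$$d(\tau):=\sum_a a\cdot\deg_Z\ch_{l-1}(\gr_F^aH_\tau),\qquad
d_\chi(\sigma):=\frac{\chi(1)}{|G|}\sum_{\tau\in G}\chi(\sigma\tau^{-1})\,d(\tau).$$
Thus $d=\sum_\chi d_\chi$, where $\chi$ runs through the irreducible characters of $G$. We say that $\chi$ has the parity of $l$ if complex conjugation acts by $(-1)^l$ in its representation.

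\begin{theor}\label{main}
Let $\sigma$ be definite and let $l\geq3$. For every subvariety $Z\subseteq Y$ of dimension $l-1$ we have, modulo $\Lambda_S$,
\begin{equation}\label{MRform}
h_Z(\sigma)\equiv-\sum_\chi\Big[\frac1{\chi(1)}\frac{L'(\bar\chi,1-l)}{L(\bar\chi,1-l)}+\frac12\Big(1+\frac12+\dots+\frac1{l-1}\Big)\Big]d_\chi(\sigma).
\end{equation}
The sum is over the irreducible characters with the parity of $l$.
\end{theor}

Theorem \ref{exact} below is an exact version, with no ambiguity at $S$.

Formula \eqref{MRform} is the $\sigma$-component of the conjecture. Multiplying it by $\chi(\sigma)$ and summing over all $\sigma\in G$ gives the arithmetic degree of the identity proposed in \cite{MR}. The factor $2$ printed there is absorbed by the arithmetic degree. There is one correction: we find $L'/L$ divided by $\chi(1)$. This factor is absent from \cite{MR} and is invisible for Dirichlet characters.

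\begin{rem}\rm
We do not prove the whole conjecture. Our identities concern intersection numbers, not classes in arithmetic Chow groups. We say nothing about eigenbundles with several Hodge types. For $l=2$ we obtain only an inequality. The case $l=1$, which contains Colmez's conjecture, is untouched.
\end{rem}

For $l=1$, the known results on CM abelian varieties are the abelian case \cite{Col,Ob} and the averaged formula \cite{AGHM,YZ}, with their consequences. For $l\geq2$, the closest results beyond \cite{MR} are the formulae for modular heights of Shimura varieties of Yuan \cite{Yu}, Bruinier--Howard \cite{BH} and Guo \cite{Guo}. They involve Dedekind zeta functions and quadratic Hecke $L$-functions, hence only characters with rational values. Over function fields, Feng, Yun and Zhang \cite{FYZ} obtain Artin $L$-functions from moduli of shtukas. As far as we know, over number fields no formula of this kind was available for a general non-abelian character.

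The proof uses neither analytic torsion nor automorphic forms. On finite covers we construct integral models $\E_x$ of $H_\sigma$ whose reductions at all primes are nef up to an error $1/x$. Passing to $\E_x$ changes the height by the terms $p^j\leq x$ of the Dirichlet series of $L'/L$ at $s=l$. We then show that the height of $\E_x$ is $O(x^{2-l})$.

Several ideas are borrowed. The local computation is a version in families of Colmez's computation of $p$-adic periods \cite{Col}, and it parallels the use of Frobenius in \cite{FYZ}. The link between numerically flat reduction and $p$-adic local systems goes back to Deninger and Werner \cite{DW}. Norms defined by $p$-adic Hodge theory are used for heights of special points in \cite{PST,GZ}. Section \ref{secvan} adapts the proof in \cite{DPS} that numerically flat bundles have vanishing Chern numbers. Section \ref{secslope} combines the arithmetic Bogomolov inequality with a variational argument in the spirit of \cite{SUZ}.

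The text is arranged as follows. Section \ref{secara} recalls what we need from Arakelov geometry. Sections \ref{secslope} and \ref{secvan} concern arbitrary unitary flat bundles. Section \ref{secGM} isolates the properties of Gauss--Manin bundles that we use, and section \ref{secfrob} constructs the models $\E_x$. The $L$-functions enter in section \ref{secL}. Section \ref{secex} gives examples.

\section{Arakelov geometry}\label{secara}

An \emph{arithmetic variety} is an integral scheme, projective and flat over $\O_k$. A \emph{cover} is a finite surjective morphism from a normal arithmetic variety. Every arithmetic variety has a regular alteration \cite{dJ}.

We divide intersection numbers on an alteration by its degree, and we also divide arithmetic ones by $[k:\Q]$. They are then invariant under pull-back. Arithmetic Chern numbers \cite{GS} are computed on any regular alteration. On a variety of dimension $l$ we write
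$$\h(\bar\E):=\adeg\,\ach_l(\bar\E).$$
The symbol $\hat\mu$ denotes the normalised slope of a hermitian bundle over a ring of integers. A hermitian bundle is \emph{flat} if its metric is flat at every complex embedding. On singular varieties, our flat bundles are always pulled back from smooth projective ones.

A hermitian $\Q$-line bundle is \emph{nef} if its curvature is semipositive, its degree on every vertical curve is nonnegative, and all algebraic points have nonnegative height. Intersection numbers of nef bundles are nonnegative. We write $\bar L(c)$ for $\bar L$ with its metric rescaled so that all heights increase by $c$.

\begin{theor}[{Zhang \cite[Th.~5.2]{Zh}}]\label{zhang}
Let $\bar L$ be nef on an arithmetic variety of dimension $m+1$ and ample on the generic fibre. If the points of height at most $b$ are Zariski dense, then $\bar L^{m+1}\leq(m+1)\,b\deg(L_k^m)$.
\end{theor}

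\begin{theor}[{Miyaoka, Moriwaki, Soul\'e; see \cite{Mo}}]\label{bog}
Let $\bar\E$ be a hermitian bundle of rank $r$ on a regular arithmetic surface. If it is semistable on the geometric generic fibre, then
$$\hat\Delta(\bar\E):=\adeg\big(\hat c_1(\bar\E)^2-2r\,\ach_2(\bar\E)\big)\geq0 .$$
\end{theor}

\begin{lemma}\label{vert}
Let $\cZ$ be regular of dimension $l$. Let $V$ be an effective Cartier divisor above $p$, pulled back from a ring of integers. Let $0\to\E'\to\E''\to\cQ\to0$ be exact, where $\E'$ and $\E''$ are vector bundles with the same metric and $\cQ$ is a vector bundle on $V$. Then, before normalisation,
$$\h(\bar\E'')-\h(\bar\E')=\log p\cdot\deg_{\F_p}\big(\ch_{l-1}(\cQ)\cap[V]\big).$$
\end{lemma}
\begin{proof}
The map $\E'\to\E''$ is an isometry at infinity. The difference of the arithmetic Chern characters is therefore represented by the localised Chern character of this complex. The normal bundle of $V$ is trivial, so this class is $\ch(\cQ)\cap[V]$; see \cite[\S\S18.1, 20.1]{Fu}.
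\end{proof}

Let $\bar\E$ have rank $r$, and let $\pi:{\rm Fl}(\E)\to\cZ$ be its bundle of complete flags. Its relative dimension is $e=r(r-1)/2$. Let $\lambda_i$ be the first arithmetic Chern class of the universal quotient of rank $i$. Put $\lambda_0=0$ and $\lambda=\sum_i\lambda_i$.

\begin{lemma}\label{flag}
Suppose that $\bar\E$ is flat and that $\dim\cZ=l\geq2$. Let $\delta>0$ be the degree of $\lambda^e$ on a fibre of $\pi$. Then
$$\delta\cdot\h(\bar\E)=\frac1{l!}\sum_{i=1}^r(\lambda_i-\lambda_{i-1})^l\,\lambda^e .$$
\end{lemma}
\begin{proof}
We have $\pi^*\ach_l(\bar\E)=\sum_i(\lambda_i-\lambda_{i-1})^l/l!+(0,\beta)$, where $\beta$ is a Bott--Chern form of type $(l-1,l-1)$. In a local flat unitary frame, $\beta$ and the curvature of $\lambda$ are pulled back from the flag manifold, which has dimension $e$. Hence $\beta\wedge c_1(\lambda)^e=0$. Multiply by $\lambda^e$ and use the projection formula.
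\end{proof}

\section{The slopes of a unitary flat bundle}\label{secslope}

N\'eron proved that the height attached to a numerically trivial line bundle is $O(\sqrt h)$, where $h\geq1$ is an ample height \cite[Th.~B.5.9]{HS}. We need the analogue in higher rank.

\begin{prop}\label{neron}
Let $\bar\E$ be a flat hermitian bundle on an arithmetic variety $\Y$, and let $h\geq1$ be an ample height on its generic fibre $Y$. There is a constant $C$ such that
$$\hat\mu(\bar\cQ)\geq-C\sqrt{h(P)}$$
for every $P\in Y(\bar k)$ and every nonzero quotient bundle $\cQ$ of $\E_P$.
\end{prop}

\begin{proof}
\emph{Step 1: reductions.} A change of integral model changes all slopes by $O(1)$. By noetherian induction, it suffices to prove the bound on a dense open subset. We may therefore pass to alterations, because on a dense open subset an ample height upstairs is $O(h)$.

First make $Y$ smooth, and arrange that the monodromy of $E=\E_k$ at one complex embedding has connected Zariski closure. Holomorphic endomorphisms of a unitary flat bundle are parallel. So, after enlarging $k$, the bundle $E$ is a sum of flat bundles with irreducible monodromy at this embedding. They remain irreducible after any further alteration. The minimal slope of an orthogonal sum is the least of the minimal slopes of the summands. We may thus assume that $\Y$ is regular, that $Y$ is geometrically connected of dimension $n\geq1$, and that $E$ is irreducible of rank $r$.

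\emph{Step 2: a curve through $P$.} By \cite[Th.~8.1]{GLL}, there is a finite morphism $u:\Y\to\PP^n_{\O_k}$. Fix $o\in\PP^n(k)$ outside the branch locus. Let $\ell$ be the line through $o$ and $u(P)$, and put $B=u^{-1}(\ell)$. For $P$ in a dense open subset, the theorems of Bertini and Lefschetz show that $B$ is smooth and connected and that $\pi_1(B)\to\pi_1(Y)$ is surjective. Then $E|_B$ is irreducible and unitary, hence stable of degree zero.

After a finite extension, the closure $\bar\ell$ is cut out by $n-1$ linear forms that are independent modulo every prime. Since $u$ is finite, their pull-backs intersect properly, with no vertical component. Their intersection is thus the closure $\bar B$. The class $\hat c_1^2-2r\,\ach_2$ of $\bar\E$ has zero curvature, so Green currents contribute nothing to its products. Hence
\begin{equation}\label{const}
\hat\Delta(\bar\E|_{\bar B})=\big(\hat c_1(\bar\E)^2-2r\,\ach_2(\bar\E)\big)\cdot u^*\overline{\O(1)}^{\,n-1}.
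\end{equation}
This number does not depend on $P$.

\emph{Step 3: a divisor at $P$.} Embed $\Y$ in a projective space, and let $\bar N$ be $\O(1)$ with the Fubini--Study metric. The degree of $B$ is fixed. The line $\ell$ has height $O(h(P))$, so $\bar N^2\cdot\bar B=O(h(P))$.

Let $\B\to\Y$ be a regular model of $B$ on which the ideal of the section defined by $P$ becomes an invertible ideal $\O(-D)$. The generic fibre of $D$ is the reduced point $P$. Put
$$g_0(y)=-\log{\rm dist}(y,P)^2,\qquad {\rm dist}(y,P)=\frac{\|y\wedge P\|}{\|y\|\,\|P\|},\qquad \hat D_0=(D,g_0).$$
The bundle $\bar M=\bar N-\hat D_0$ is generated by the linear forms vanishing at $P$, and it carries the quotient metric. The height of a point $y$ for $\bar M$ is the height of the line joining $y$ to $P$, minus $h_{\bar N}(P)$. For $y=P$ one takes the tangent line. Therefore $\bar M(h_{\bar N}(P))$ is nef, and $\bar M^2\geq-O(h(P))$. Since $\hat D_0$ is effective, $\bar N\cdot\bar M\leq\bar N^2$. It follows that
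$$\hat D_0^2\geq\bar M^2-\bar N^2\geq-O(h(P)).$$

Choose $\varepsilon>0$ such that, at every complex embedding, $E$ has a flat unitary frame on every ball of radius $\varepsilon$. Fix a smooth function $\psi$ with $\psi(s)=0$ for $s\leq-2\log(\varepsilon/2)$ and $\psi(s)=s$ for large $s$. Put $g=\psi(g_0)$ and $\hat D=(D,g)$. The function $g-g_0$ is smooth on the ambient projective space, and its $C^2$-norm is independent of $P$. The curvature of $\hat D_0$ is a difference of two semipositive forms of bounded mass. Thus $\hat D^2-\hat D_0^2=O(1)$, and
\begin{equation}\label{self}
\hat D^2\geq-O(h(P)).
\end{equation}

\emph{Step 4: a fractional modification.} Let $\cQ$ have rank $q$, with $0<q<r$. Regard it as a constant bundle on $\B$. Let $m\geq r$ be an integer and put $t=1/m$. By extracting roots of local equations, we find a regular alteration $\B'\to\B$, generically Galois, on which $D=mD'$ with $D'$ a Cartier divisor. Since $D'$ maps into the section $P$, there is a surjection $\E\to\cQ|_{D'}$. Let $\E'$ be its kernel.

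The bundle $\E'$ is semistable on the geometric generic fibre. Indeed, a maximal destabilising subsheaf would be Galois invariant. It would therefore be contained in the pull-back of a proper subbundle of $E|_B$ of the same rank. By stability, its normalised slope would be at most $-1/r$. But $\E'$ has slope $-tq/r>-1/r$.

On the ball of radius $\varepsilon$ about $P$, parallel transport gives an orthogonal decomposition $E=W\oplus\cQ$. There $\E'=W\oplus\cQ(-D')$. Give it the sum metric, using the Green function $tg$ for $D'$. Outside the ball of radius $\varepsilon/2$ this is the metric of $E$, so we obtain a smooth metric on $\E'$. We claim that
\begin{equation}\label{Kid}
\ach(\bar\E)-\ach(\bar\E')=\ach(\bar\cQ)-\ach\big(\bar\cQ(-t\hat D)\big).
\end{equation}
To see this, let $\mathcal F$ be the fibre product of $\E$ and $\cQ$ over $\cQ|_{D'}$. It lies in exact sequences
$$0\to\E'\to\mathcal F\to\cQ\to0,\qquad0\to\cQ(-D')\to\mathcal F\to\E\to0 .$$
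On the ball, $\mathcal F=W\oplus\mathcal F_0$ with $\mathcal F_0\subset\cQ\oplus\cQ$. Give $\mathcal F_0$ a metric that is invariant under exchange of the two factors and equals the sum metric near the boundary of the ball. Extend it by the metric of $\E\oplus\cQ$. On the ball, the exchange identifies the two sequences up to an isometrically split summand $W$. Elsewhere both sequences split isometrically. Their Bott--Chern forms coincide, and \eqref{Kid} follows.

\emph{Step 5: conclusion.} The vertical components of $D$ are contracted in $\Y$, and $\bar\E$ is flat. Hence $\hat c_1(\bar\E)\cdot\hat D=r\hat\mu(\bar\E_P)$. Theorem \ref{bog} and \eqref{Kid} give
$$0\leq\hat\Delta(\bar\E')=\hat\Delta(\bar\E|_{\bar B})+2rqt\big(\hat\mu(\bar\cQ)-\hat\mu(\bar\E_P)\big)-q(r-q)t^2\hat D^2 .$$
By \eqref{const} and \eqref{self},
$$\hat\mu(\bar\cQ)\geq\hat\mu(\bar\E_P)-O\big(m+h(P)/m\big).$$
Take $m=r\lceil\sqrt{h(P)}\rceil$. Finally, $\hat\mu(\bar\E_P)=O(\sqrt{h(P)})$ by N\'eron's theorem for $\det E$. This also covers the case $q=r$.
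\end{proof}

\section{A vanishing criterion}\label{secvan}

\begin{prop}\label{vanish}
Let $\bar\E$ be a flat hermitian bundle on an arithmetic variety $\cZ$ of dimension $l\geq2$. Let $\N$ be an ample line bundle on $\cZ$. Suppose given, for each integer $x\geq2$, a vector bundle $\E_x$ on a cover $\cZ_x$ of $\cZ$, with the following properties.
\begin{itemize}
\item[(a)] For every smooth projective curve $\Gamma$ mapping to a geometric closed fibre of $\cZ_x$, every quotient bundle of $\E_x|_\Gamma$ has slope at least $-x^{-1}\deg_\Gamma\N$.
\item[(b)] We have $\E\subseteq\E_x\subseteq a_x^{-1}\E$ for a nonzero algebraic integer $a_x$ of logarithmic height $O(x)$.
\end{itemize}
Give $\E_x$ the metric of $\E$. Then $\h(\bar\E_x)=O(x^{2-l})$.
\end{prop}

\begin{proof}
Give $\N$ a positive metric whose height function $h$ is at least $1$. By Proposition \ref{neron} and the first inclusion in (b), every quotient of $(\E_x)_P$ has slope at least
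$$-C\sqrt{h(P)}\geq-h(P)/x-C^2x .$$
On ${\rm Fl}(\E_x)$ put
$$\zeta_0=(x^{-1}\bar\N)(C^2x),\qquad\zeta_i=\lambda_i+i\zeta_0\quad(1\leq i\leq r),\qquad\zeta=\sum_{i=0}^r\zeta_i .$$
Each $\zeta_i$ is nef. Its heights are nonnegative by the bound above, its vertical degrees are nonnegative by (a), and its curvature is semipositive because $\bar\E$ is flat. Moreover, $\zeta$ is ample on the generic fibre.

The generic fibre has dimension $e+l-1$. The curvature of $\lambda$ is locally pulled back from a manifold of dimension $e$. So the only term that contributes to the degree of $\zeta$ is a fixed multiple of $\lambda^e(x^{-1}\N)^{l-1}$. This degree is $O(x^{1-l})$.

Fix a Zariski dense set of algebraic points of bounded height on ${\rm Fl}(\E)$. For instance, pull back the points whose coordinates are roots of unity along a finite map onto a projective space. By (b), the preimages of these points in ${\rm Fl}(\E_x)$ have height $O(x)$ for $\zeta$. Theorem \ref{zhang} now gives $\zeta^{e+l}=O(x^{2-l})$.

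Every monomial of degree $e+l$ in the $\zeta_i$ lies between $0$ and $\zeta^{e+l}$. By Lemma \ref{flag}, $\h(\bar\E_x)$ is a linear combination of these monomials, with coefficients depending only on $r$ and $l$.
\end{proof}

\section{Gauss--Manin bundles}\label{secGM}

Let $S$ contain the primes ramified in $k$ and the primes $p\leq w+2$. Let $\Y$ be smooth and projective over $\O_{k,S}$, with generic fibre $Y$.

\begin{defin}
A crystalline system of weight $w$ on $\Y$ is a vector bundle $\H$ with an integrable connection, a filtration $F^\bullet$ by subbundles with jumps in $[0,w]$, and a compatible action of $\O_K$, subject to the following conditions.
\begin{itemize}
\item[(i)] At each complex embedding of $k$, it comes from a polarisable variation of rational Hodge structures of weight $w$ with an action of $K$.
\item[(ii)] For each $p\in S$ there is a $\Z_p$-local system $T_p$ on $Y$ with an action of $\O_K$. It is de Rham at each place above $p$, and its associated filtered bundle is equivariantly isomorphic to $\H$.
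\item[(iii)] At each prime $\p$ of $\O_{k,S}$, the completion of $\H$ underlies a Fontaine--Laffaille module in the sense of \cite{Fa}, whose Frobenius commutes with $\O_K$.
\end{itemize}
\end{defin}

No compatibility between different primes is required.

\begin{prop}\label{GM}
Let $H$ be as in the introduction, and suppose that some $\sigma$ is definite. After a finite \'etale cover of $U$, the bundle $H$ extends to a crystalline system on a model over $\O_{k,S}$ of a smooth compactification $Y$, for $S$ large enough. If $U$ is projective, no cover is needed.
\end{prop}

\begin{proof}
Pass to a cover on which the monodromy is trivial modulo $3$, and compactify with a normal crossings boundary. The local monodromies are then unipotent. They are unitary on the $\sigma$-eigenspace, hence trivial there. They are matrices over $K$, so they are trivial. The variation of Hodge structures therefore extends to $Y$. Deligne's extension of $H$ has no poles, and its Hodge filtration consists of subbundles. Spreading out gives $\Y$ and $\H$, and (i) holds.

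A lattice in the $p$-adic realisation extends to $Y$ by purity. On $U$ it is de Rham, with associated bundle $H$, by \cite[Th.~8.8]{Sch} and \cite[Th.~1.1]{DLLZ}. A local system that is de Rham at one point is de Rham everywhere \cite{LZ}. Its associated bundle on $Y$ is $H$, because an extension without poles is unique. This proves (ii).

After enlarging $S$, condition (iii) holds away from the boundary by \cite[Th.~6.2]{Fa}. The Frobenius is the crystalline one, so it commutes with correspondences. It remains to extend it across the boundary. The connection on the completion of $\Y$ is convergent, since this can be checked on a dense open formal subscheme. The Gauss--Manin $F$-isocrystal of a liftable family is overconvergent \cite{Ts}. Restriction from convergent isocrystals on $\Y_\p$ to isocrystals on the open part, overconvergent along the boundary, is fully faithful \cite[Th.~5.2.1]{Ke}. Hence Frobenius extends as an isomorphism after inverting $p$.

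For a local lift $\Phi$ of Frobenius, consider the resulting map $\Phi^*(\sum_ap^{-a}F^a)\to\H[1/p]$. It identifies its source with $\H$ outside a subset of codimension two of a regular scheme. It therefore does so everywhere, which proves (iii).
\end{proof}

\section{Modifications by roots of Frobenius}\label{secfrob}

Fix a crystalline system $\H=\bigoplus_\tau\H_\tau$, a definite $\sigma$, and any flat metric on $\H_\sigma$. Let $Z\subseteq Y$ have dimension $l-1\geq1$. Choose a normal arithmetic variety $\cZ$ whose restriction to $\O_{k,S}$ is the normalisation of the closure of $Z$ in $\Y$. Let $\cZ^+$ be the normalisation of $\cZ$ in an algebraic closure of its function field. It is the limit of the covers of $\cZ$.

Let $\p$ be a prime of $k$ above $p$. To an affine open subset of $\cZ$, attach the $\p$-adic completion $R$ of the ring of its preimage in $\cZ^+$. This ring is $p$-torsion free and perfectoid \cite[Ex.~3.8]{BIM}.

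We use the following gluing procedure. Take a vector bundle $\E$ on $\cZ^+$ away from $\p$, together with finite projective $R$-lattices in the modules $\E\otimes R[1/p]$, compatible with restriction. By \cite{BL}, these data glue to a vector bundle on $\cZ^+$. Any finite collection of such bundles, of their finitely presented quotients, and of maps between them descends to a cover of $\cZ$.

\medskip
{\bf The primes in $S$.} Let $p\in S$. By (ii), the sheaf $T_p\otimes\hat\O$ has a functorial Hodge--Tate filtration with graded pieces $\gr^a\H\otimes\hat\O(-a)$; see \cite[\S7]{Sch} and \cite[\S2.2]{CS}. On the $\sigma$-part there is only one piece. The generic fibre of $\cZ^+$ is simply connected, so $T_p$ and $\Z_p(1)$ are constant on it. Trivialising the Tate twist and evaluating on $R[1/p]$, we obtain a lattice
$$T_p\otimes_{\O_K\otimes\Z_p,\sigma}R\subset\H_\sigma\otimes R[1/p].$$
Glue these lattices to $\H_\sigma$ at all primes above $S$. We obtain a flat hermitian bundle $\bar\E$ on a cover of $\cZ$, which we call the \emph{\'etale extension} of $\bar\H_\sigma$. By construction, $\E$ is trivial on the fibres of $\cZ^+$ above $S$. Since it extends $\H_\sigma$, we have
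$$\h(\bar\E)\equiv h_Z(\sigma)\pmod{\Lambda_S}.$$

\medskip
{\bf The other primes.} Let $p\notin S$, and let $\phi\in G$ be the arithmetic Frobenius of $\p\cap K$. Write ${\rm Fr}$ for absolute Frobenius.

\begin{prop}\label{frob}
There is a chain $\E=\E^{(1)}\subseteq\E^{(2)}\subseteq\cdots$ of vector bundles on $\cZ^+$, all equal away from $\p$, such that for every $j\geq1$:
\begin{itemize}
\item[(1)] $({\rm Fr}^j)^*\E^{(j)}\simeq\H_{\phi^j\sigma}$ on the fibre above $\p$;
\item[(2)] $p^{w/p^j}\E^{(j+1)}\subseteq\E^{(j)}$;
\item[(3)] $\displaystyle\h(\bar\E^{(j+1)})-\h(\bar\E^{(j)})=\frac{\log{\rm N}\p}{[k:\Q]}\;p^{-jl}\,d(\phi^j\sigma)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $A=W(R^\flat)$, with its Frobenius automorphism $\varphi$. Choose compatible $p$-power roots of $p$ in $\bar\Z$. They define $p^\flat$ and $\xi=p-[p^\flat]$, and $A/\xi=R$.

By \cite{IKY}, Fontaine--Laffaille modules with weights in $[0,p-2]$ are equivalent to locally filtered free prismatic $F$-crystals with those weights. Evaluate the crystal attached to $\H$ on the prism $(A,\xi)$. We obtain a finite projective $A$-module $N$ and an injection $M:=\varphi^*N\hookrightarrow N$. Both are $\O_K$-equivariant and functorial in $R$, and they have the following properties.
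\begin{itemize}
\item $M/\xi=\H\otimes R$, and $F^a$ is the image of $M\cap\xi^aN$.
\item Locally, $N$ has a basis $(e_i)$ such that $(\xi^{a_i}e_i)$ is a basis of $M$, with $0\leq a_i\leq w$.
\end{itemize}

Put $P_i=M+\xi^iN$, so that $N=P_0\supseteq\dots\supseteq P_w=M$. Let $C_a$ be the image of $N\cap\xi^{-a}M$ in $N/\xi$. Division by powers of $\xi$ gives natural isomorphisms
$$P_i/P_{i+1}\simeq(N/\xi)/C_i,\qquad\gr^a\H\otimes R\simeq C_a/C_{a-1},$$
as one checks in a local basis. Thus $P_i$ is finite projective over $A$. The quotient $P_i/P_{i+1}$ is finite projective over $R$, and it has a natural filtration with graded pieces $\gr^a\H\otimes R$ for $a>i$.

The prime $p$ is unramified in $k$. So $A$ is an $\O_{k,\p}$-algebra, and all these modules split into $\tau$-parts. We have $M_{\phi\tau}=\varphi^*N_\tau$. Define
$$M^{(j)}:=(\varphi^{-j})^*M_{\phi^j\sigma}\ \subseteq\ (\varphi^{-j})^*N_{\phi^j\sigma}=M^{(j+1)}.$$
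Since $\sigma$ is definite, $M_\sigma=\xi^aN_\sigma$ for a single $a$. Multiplication by $\xi^a$ therefore identifies $M^{(1)}/\xi$ with $\H_\sigma\otimes R$.

Let $j\geq1$. The modules $(\varphi^{-j})^*(P_i)_{\phi^j\sigma}$ form a chain from $M^{(j+1)}$ to $M^{(j)}$. The successive quotients are projective over $A/\varphi^{-j}(\xi)$. The image of $\varphi^{-j}(\xi)$ in $R$ is $p-p^{1/p^j}$, a unit multiple of
$$\varpi:=p^{1/p^j}.$$
This is a nonzerodivisor, so the chain remains injective modulo $\xi$. We obtain a chain of lattices from $M^{(j+1)}/\xi$ to $M^{(j)}/\xi$. Its successive quotients $\cQ_0,\dots,\cQ_{w-1}$ are projective over $R/\varpi$. All of this is functorial in $R$, so it glues. Let $\E^{(j)}$ be the bundle defined by the lattices $M^{(j)}/\xi$. Then (2) holds.

The map $\varphi$ induces absolute Frobenius on the quotients $R/p$ and $R/\varpi$ of $A$. This gives (1). It also shows that $({\rm Fr}^j)^*\cQ_i$ is filtered, with graded pieces $\gr^a\H_{\phi^j\sigma}$ for $a>i$.

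Descend to a cover and pass to a regular alteration. The divisor $V$ above $\p$ defined by $\varpi$ is $p^{-j}$ times the fibre above $\p$. Pull-back by Frobenius multiplies $\ch_{l-1}$ by $p^{l-1}$. Hence
$$\sum_i\deg\big(\ch_{l-1}(\cQ_i)\cap[V]\big)=p^{-j(l-1)}\sum_aa\deg\big(\ch_{l-1}(\gr^a\H_{\phi^j\sigma})\cap[V]\big).$$
By flatness, the Chern numbers of $\gr^a\H_{\phi^j\sigma}$ on the special and generic fibres agree. Now Lemma \ref{vert} gives (3).
\end{proof}

\section{Logarithmic derivatives of Artin $L$-functions and arithmetic Chern classes}\label{secL}

We keep the notation of section \ref{secfrob}. Let $L_S(\chi,s)$ be the Artin $L$-function without its Euler factors at $S$.

\begin{theor}\label{exact}
Let $\H$ be a crystalline system and let $\sigma$ be definite. Let $\bar\E$ be the \'etale extension of $\bar\H_\sigma$ along a subvariety $Z$ of dimension $l-1$. If $l\geq3$, then
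$$\boxed{\ \adeg\,\ach_l(\bar\E)=\sum_\chi\frac1{\chi(1)}\,\frac{L_S'(\chi,l)}{L_S(\chi,l)}\;d_\chi(\sigma).\ }$$
If $l=2$, the left side is at most the right side.
\end{theor}

\begin{proof}
Choose an ample bundle $\N$ on $\cZ$ such that every $\H_\tau\otimes\N$ is globally generated over $\O_{k,S}$. Let $x\geq2$. For $p\notin S$, let $J_p$ be the least integer with $p^{J_p}>x$. Let $\E_x$ be the bundle that agrees with $\E$ above $S$, and with $\E^{(J_p)}$ at each prime above $p\notin S$. Only primes $p\leq x$ are modified, so $\E_x$ is defined on a cover.

We check the hypotheses of Proposition \ref{vanish}, over a cover on which $\E$ is defined. Condition (a) may be checked after a finite cover of the curve $\Gamma$. Above $S$, the bundle $\E_x$ then becomes trivial. Above $p\notin S$, its pull-back by ${\rm Fr}^{J_p}$ becomes some $\H_\tau$, whose quotients have slope at least $-\deg_\Gamma\N$. The quotients of $\E_x$ thus have slope at least $-p^{-J_p}\deg_\Gamma\N$, which proves (a). Condition (b) holds with $a_x=\prod_{p^j\leq x}p^{w/p^j}$, whose height is $O(\log x)$.

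For $l\geq3$ we conclude that $\h(\bar\E_x)\to0$. For $l=2$, we have $\hat c_1(\bar\E_x)^2\leq0$ by the Hodge index theorem of Faltings and Hriljac, and $\hat\Delta(\bar\E_x)\geq0$ by Theorem \ref{bog}. So in that case $\h(\bar\E_x)\leq0$.

Let $\mathcal C_p\subseteq G$ be the Frobenius class of $p$. Summing Proposition \ref{frob}(3) over the primes of $k$ gives
$$\h(\bar\E_x)=\h(\bar\E)+\sum_{\substack{p\notin S,\ j\geq1\\ p^j\leq x}}\frac{\log p}{p^{jl}}\cdot\frac1{|\mathcal C_p|}\sum_{\phi\in\mathcal C_p}d(\phi^j\sigma).$$
The function $d_\chi$ is a combination of matrix coefficients of the representation with character $\chi$. By Schur's lemma, the inner average equals $\sum_\chi\chi(\phi^j)d_\chi(\sigma)/\chi(1)$. Finally,
$$\sum_{p\notin S}\sum_{j\geq1}\chi(\phi_p^j)\,p^{-jl}\log p=-\frac{L_S'(\chi,l)}{L_S(\chi,l)},\qquad\phi_p\in\mathcal C_p,$$
and this series converges absolutely. Let $x$ tend to infinity.
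\end{proof}

To apply the functional equation we need to know which characters occur.

\begin{lemma}\label{parity}
We have $d(\sigma)=0$ if $\sigma$ is definite. We have $d_\chi=0$ unless $\chi$ has the parity of $l$.
\end{lemma}
\begin{proof}
Each $H_\tau$ has an integrable connection, so $\deg_Z\ch_{l-1}(H_\tau)=0$. This gives the first assertion.

Fix an embedding of $k$ in $\C$, and let $c\in G$ be the induced complex conjugation. The conjugate of $\gr^aH_\tau$ is isomorphic to $\gr^{w-a}H_{c\tau}$ as a $C^\infty$-bundle. Hence
$$d(c\tau)=(-1)^{l-1}\sum_a(w-a)\deg_Z\ch_{l-1}(\gr^aH_\tau)=(-1)^ld(\tau).$$
Write $d_\chi(\tau)={\rm Tr}(\rho(\tau)B)$, where $\rho$ has character $\chi$. Then $B$ kills the image of $\rho(c)-(-1)^l$ for every complex conjugation $c$. These images span a subrepresentation. If $B\neq0$, it must be zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
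By Proposition \ref{GM}, we may apply Theorem \ref{exact}. Let $\chi$ have the parity of $l$. Its archimedean factor is $\Gamma_{\mathbb R}(s+\epsilon)^{\chi(1)}$, where $\epsilon\in\{0,1\}$ and $\epsilon\equiv l\pmod2$. This factor is finite and nonzero at $s=l$ and at $s=1-l$. The functional equation gives
$$\frac{L'(\chi,l)}{L(\chi,l)}=-\frac{L'(\bar\chi,1-l)}{L(\bar\chi,1-l)}-\log\mathfrak f(\chi)-\chi(1)\gamma_l .$$
Here $\mathfrak f(\chi)$ is the Artin conductor and $\gamma_l$ depends only on $l$. The conductor and the Euler factors at $S$ contribute elements of $\Lambda_S$. By Lemma \ref{parity}, $\sum_\chi d_\chi(\sigma)=d(\sigma)=0$. So neither $\gamma_l$ nor the harmonic number contributes to the sum, and \eqref{MRform} follows.
\end{proof}

\begin{rem}\rm
The right side of Theorem \ref{exact} depends only on the numerical class of $Z$. Numerically trivial cycles therefore have height zero for $\ach_l(\bar\E)$ when $l\geq3$. This is what one expects if the Chern classes of these bundles vanish in the rational Chow ring, as conjectured in \cite[\S7]{MR} and, for flat automorphic bundles, in \cite{EH}.
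\end{rem}

\section{Examples}\label{secex}

{\bf Separation of weights.} Suppose that $\mu_n$ acts on $X$ over $U$. Take $K=\Q(\mu_n)$, and let $H$ be the part of $R^wf_*\Omega^\bullet_{X/U}$ on which $\mu_n$ acts by primitive characters. The arithmetic Gauss--Bonnet formula of \cite{MR} computes an alternating sum over $w$. For a definite eigenbundle and $l\geq3$, Theorem \ref{main} computes numerically the term of weight $w$ by itself. No assumption is made on the other weights.

{\bf Cyclic covers of projective space.} Let $U$ parametrise $m\geq w+3$ linear forms $\ell_1,\dots,\ell_m$ in general position on $\PP^w$. The cover $y^m=\ell_1\cdots\ell_m$ is a finite quotient of the smooth complete intersection given by $x_i^m=\ell_i$. Its primitive eigenspaces in degree $w$ are indexed by the integers $0<b<m$ prime to $m$. With a suitable convention for the action, their Hodge numbers are
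$$h^{a,w-a}_b=\binom{m-b-1}{a}\binom{b-1}{w-a}.$$
The eigenspaces $b=1$ and $b=m-1$ are definite, while the others can have up to $w+1$ Hodge types. The family degenerates at the boundary, so the theorems of \cite{MR} do not apply on a compactification. Theorem \ref{main} expresses the heights for the two definite eigenbundles through Dirichlet $L$-functions and the Hodge bundles of the remaining eigenspaces.

{\bf Every Artin character occurs.} Let $l\geq3$, and let $\chi$ be an irreducible Artin character with the parity of $l$. It factors through a Galois CM field $K$ of degree greater than $2$ containing $\sqrt{-1}$. Let $\psi$ be a Dirichlet character of $G$ with the same parity.

Let $Y$ be a component, at neat level, of a unitary Shimura variety of PEL type over $K$, with signature $(1,l-1)$ at one place and definite signature at the others. It is projective of dimension $l-1$. Let $H$ be the first de Rham cohomology of its universal abelian scheme, labelled so that $\omega=F^1H_1$ is an ample line bundle. Take $Z=Y$. Every $\sigma\neq1,c$ is definite, and
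$$d(1)=(-1)^ld(c)=\frac{\deg\omega^{l-1}}{(l-1)!}>0 .$$
The function $\chi/\chi(1)-\psi$ vanishes at $1$ and at $c$. Theorem \ref{main} therefore gives, modulo $\Lambda_S$,
$$\frac1{\chi(1)}\frac{L'(\chi,1-l)}{L(\chi,1-l)}\equiv\frac{L'(\psi,1-l)}{L(\psi,1-l)}-\frac1{2d(1)}\sum_{\sigma\neq1,c}\Big(\frac{\chi(\sigma)}{\chi(1)}-\psi(\sigma)\Big)h_Y(\sigma).$$
Thus every logarithmic derivative that appears in the conjecture for $l\geq3$ is a combination of arithmetic Chern numbers and a single Dirichlet term.

\end{document}
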